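\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\PSH}{PSH}
\newcommand{\ddc}{dd^c}
\newcommand{\cE}{\mathcal E^1}
\newcommand{\WP}{\omega_{\mathrm{WP}}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}

\title[CscK metrics on Calabi--Yau fibrations]{Existence and convergence of cscK metrics on Calabi--Yau fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study constant scalar curvature K\"ahler metrics on the total space of a Calabi--Yau fibration, in classes close to the pullback of an arbitrary K\"ahler class of the base. The base may be singular and of any dimension, and nothing is assumed about the singular fibres. We prove that such metrics exist if the twisted Mabuchi energy of the base is coercive, and that they then converge in the Gromov--Hausdorff topology to the completion of the unique twisted cscK metric of the base. For projective fibrations the coercivity threshold of the total space converges to that of the base, so the criterion is sharp except when the latter is zero.
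\end{abstract}

\maketitle

\section{Introduction}

A K\"ahler class contains a constant scalar curvature K\"ahler (cscK) metric if its Mabuchi energy is coercive \cite{CC1,CC2}, and contains none if this energy is unbounded below \cite{BB}. It is hard to decide which case occurs. Near the boundary of the K\"ahler cone one can hope to reduce the question to a simpler space. Arezzo--Pacard \cite{AP} did this for blow-ups and for resolutions of orbifold points. Fine \cite{Fi1,Fi2} did it for holomorphic submersions with small fibres, where the limit problem is a cscK equation on the base twisted by a Weil--Petersson form; see also \cite{St,DS}. Most fibrations, however, have singular fibres. The best understood example is the canonical fibration of a minimal model.

\begin{Th}[Jian--Shi--Song \cite{JSS}, Fong--Liu \cite{FL}]\label{known}
Let $(X,\omega_X)$ be a compact K\"ahler manifold with $K_X$ semi-ample. For small $\ve>0$ the class $c_1(K_X)+\ve[\omega_X]$ contains a cscK metric. As $\ve\to0$ these metrics converge in the Gromov--Hausdorff topology to the completion of the twisted K\"ahler--Einstein metric of the canonical model.
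\end{Th}

The convergence was conjectured in \cite{JSS}. Before \cite{FL}, W.~Liu \cite{Liu} had proved smooth convergence outside a divisor when $K_X$ is big, and Guo--Jian--Shi--Song \cite{GJSS} had bounded the potentials and the diameters. In these works the limit class is the canonical class. This gives the Mabuchi energy a favourable sign, and the limit is known in advance from a second order equation \cite{ST}. The purpose of this paper is to treat every fibration along which $K_X$ is trivial, and every K\"ahler class on its base.

We write $\ddc=\sqrt{-1}\partial\bar\partial$ and let $c_1(X)$ be the class of the Ricci forms. Let $(X,\omega_X)$ be a compact connected K\"ahler manifold of dimension $n\ge2$, and let $(Y,\beta)$ be a normal compact K\"ahler space of dimension $m\geq1$. Put $d=n-m$. A surjective holomorphic map $f:X\to Y$ with connected fibres is a \emph{Calabi--Yau fibration} if
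\[
c_1(X)=[f^*\theta]
\]
for a $(1,1)$-form $\theta$ on $Y$ with smooth local potentials. This holds if $K_X\sim_{\mathbb Q}f^*D$ for a $\mathbb Q$-Cartier divisor $D$. We usually omit $f^*$. Let $Y^\circ$ be the set of smooth points of $Y$ over which $f$ is a submersion, and put $X^\circ=f^{-1}(Y^\circ)$. Let $\Omega$ be the volume form of mass one on $X$ with $\Ric(\Omega)=\theta$, and set
\[
\nu=f_*\Omega,\qquad \WP=\Ric(\nu)-\theta\quad\text{on }Y^\circ .
\]
This Weil--Petersson form is semi-positive, by \cite{Be} applied to $-K_X$, which is Hermitian flat over small balls of $Y^\circ$.

For a K\"ahler form $\gamma$ on $X$, let $|\gamma|$ be the least $\ve$ with $\gamma\le\ve\omega_X$. Our reference metrics are
\[
\omega_\gamma=\eta+\gamma,\qquad \eta=f^*\beta,\qquad V_\gamma=\int_X\omega_\gamma^n .
\]
We let $|\gamma|\to0$ in any manner, so the fibres may shrink at different rates in different directions. For $\vp$ in the finite energy class $\cE(X,\omega_\gamma)$, with $\omega=\omega_\gamma+\ddc\vp$, and a smooth closed $(1,1)$-form $\chi$, put $\MA(\vp)=\omega^n/V_\gamma$ and
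\begin{gather*}
E(\vp)=\frac1{(n+1)V_\gamma}\sum_{k=0}^n\int_X\vp\,\omega^k\wedge\omega_\gamma^{n-k},\qquad
E^\chi(\vp)=\frac1{V_\gamma}\sum_{k=0}^{n-1}\int_X\vp\,\chi\wedge\omega^k\wedge\omega_\gamma^{n-1-k},\\
\underline\chi=\frac n{V_\gamma}\int_X\chi\wedge\omega_\gamma^{n-1},\qquad J(\vp)=\sup\vp-E(\vp).
\end{gather*}
With $\Ent$ the entropy relative to $\Omega$, the Mabuchi energy and its coercivity threshold are
\[
M_\gamma(\vp)=\Ent(\MA(\vp))-E^\theta(\vp)+\underline\theta E(\vp),\qquad
\sigma_\gamma=\sup\{s:\inf(M_\gamma-sJ)>-\infty\}.
\]
The same formulas with $(Y,m,\beta,\nu)$ in place of $(X,n,\omega_\gamma,\Omega)$ define the twisted Mabuchi energy $M_Y$ and its threshold $\sigma_Y$. We add a subscript $\gamma$ or $Y$ to the other symbols when needed. By a \emph{twisted cscK metric} we mean a current $\beta_\psi=\beta+\ddc\psi$ such that $\psi$ minimizes $M_Y$ on $\cE(Y,\beta)$. We will show that it is a smooth K\"ahler metric on $Y^\circ$ whose scalar curvature satisfies
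\begin{equation}\label{twisted}
S(\beta_\psi)-\tr_{\beta_\psi}\WP=\underline\theta_Y .
\end{equation}

\begin{Th}\label{main}
Let $f:X\to Y$ be a Calabi--Yau fibration and $\beta$ any K\"ahler form on $Y$.
\begin{enumerate}
\item Suppose that $\sigma_Y>0$. Then $[\omega_\gamma]$ contains a cscK metric whenever $|\gamma|$ is small, and $[\beta]$ contains exactly one twisted cscK metric $\omega_Y$. As $|\gamma|\to0$, the cscK metrics converge to $f^*\omega_Y$ as currents, and to the metric completion of $(Y^\circ,\omega_Y)$ in the Gromov--Hausdorff topology.
\item We have $\liminf_{|\gamma|\to0}\sigma_\gamma\ge\sigma_Y$. If $X$ and $Y$ are projective, then
\[
\lim_{|\gamma|\to0}\sigma_\gamma=\sigma_Y .
\]
In that case, if $\sigma_Y<0$, then $[\omega_\gamma]$ contains no cscK metric when $|\gamma|$ is small.
\end{enumerate}
\end{Th}

The classes $[\beta]$ and $[\gamma]$ need not be rational in (2). The next result describes the condition $\sigma_Y>0$ in terms of metrics.

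\begin{Th}\label{second}
Let $f:X\to Y$ be a Calabi--Yau fibration.
\begin{enumerate}
\item $\sigma_Y>0$ if and only if $[\beta]$ contains exactly one twisted cscK metric. If no nonzero holomorphic vector field on $Y$ lies in the kernel of $\WP$, there is at most one.
\item If $|\gamma_j|\to0$ and $\omega_{\gamma_j}+\ddc\vp_j$ are cscK metrics with $J(\vp_j)$ bounded, then a subsequence converges to a twisted cscK metric, in both senses of Theorem \ref{main}.
\end{enumerate}
\end{Th}

Thus, in the absence of such vector fields, $\sigma_Y>0$ is necessary and sufficient for the existence of a family of cscK metrics with bounded potentials.

Theorem \ref{known} is the case $\theta=-\beta$, $\gamma=\ve\omega_X$, in which $\sigma_Y>0$ automatically. The case $\theta=0$ is the collapsing of Ricci-flat metrics \cite{GW,To,STZ}. The case $\theta=\beta$ covers the anticanonical fibrations of manifolds with $-K_X$ semi-ample. There the sign of $\sigma_Y$ depends on the singular fibres, and for smooth $Y$ its positivity can be tested by the valuative criterion of \cite{BBJ}. Here is an explicit family with bases of every dimension. Its members have negative Kodaira dimension when $k\le m$.

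\begin{Cor}\label{example}
Let $X\subset\mathbb P^m\times\mathbb P^{d+1}$ be a general hypersurface of bidegree $(k,d+2)$, where $k\ge1$ and $1\le m\le d(d-1)/2$. Then $c_1(\mathcal O_X(1,0))+[\gamma]$ contains a cscK metric whenever $|\gamma|$ is small.
\end{Cor}

The closest earlier existence results concern two extreme cases. When $Y$ is a curve and $X$ is polarized, Hattori \cite{Ha} proved that uniform adiabatic K-stability is equivalent to log-twisted K-stability of the base, and obtained cscK metrics. Over bases of higher dimension he proved algebraic necessary conditions. When $f$ is bimeromorphic, existence is contained in the work of Boucksom--Jonsson--Trusiani \cite{BJT}, and Pan--T\^o \cite{PT} constructed singular cscK metrics as subsequential limits. To our knowledge the existence criterion is new for singular fibrations with $2\le m<n$, and the Gromov--Hausdorff convergence in general classes is new even over curves.

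The proof has the following steps.
\begin{enumerate}
\item In Sections \ref{sC0} and \ref{sC2} we prove estimates that depend only on the entropy. They end with a gradient estimate for the heat flow, which replaces a lower bound for the Ricci curvature.
\item In Section \ref{sM} we show that $M_Y$ is the variational limit of $M_\gamma$, although the dimension drops. This gives existence and a uniform entropy bound.
\item In Section \ref{sU} we compare $M_\gamma$ with $M_Y$ on potentials of arbitrarily large entropy. This gives the upper bound for $\sigma_\gamma$.
\item In Section \ref{sY} we prove regularity and uniqueness on $Y$, and in Section \ref{sGH} we prove that the distances converge.
\end{enumerate}

Three points are not settled here. We do not decide existence when $\sigma_Y=0$. We do not study higher order convergence when $d>0$. Finally, we do not prove that the completion of $(Y^\circ,\omega_Y)$ is homeomorphic to $Y$ when $Y$ is singular. For smooth $Y$ this follows from the bounds \eqref{regular} together with \cite{Ko,GSS}.

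\section{\texorpdfstring{$C^0$}{C0} estimates}\label{sC0}

We assume throughout that $|\gamma|\le1$. Fix finitely many local embeddings covering $Y$, in each of which $\beta$ extends to a K\"ahler metric of bounded curvature. Norms of smooth forms on $Y$ are computed from extensions in these embeddings.

Section \ref{sY} needs a twisted version of the cscK equation. So let $\xi\ge0$ be a $(1,1)$-form on $Y$ with smooth local potentials and $\|\xi\|_{C^1}\le1$. We consider K\"ahler metrics $\omega=\omega_\gamma+\ddc\vp$, $\sup\vp=0$, which solve
\begin{equation}\label{eq}
\mu:=\MA(\vp)=e^F\Omega,\qquad \Delta F=\tr_\omega(\theta-\xi)-(\underline\theta-\underline\xi),
\end{equation}
where $\Delta=\tr_\omega\ddc$. Since $\Ric(\omega)=\theta-\ddc F$, the case $\xi=0$ is the cscK equation. There is a fixed $\Lambda$ with $\pm\theta\le\Lambda\beta$ and $\pm(\theta-\xi)\le\Lambda\beta$, and hence $|\underline\theta-\underline\xi|\le n\Lambda$. In this section and the next we assume
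\[
\Ent(\mu)=\int_XFe^F\Omega\le A .
\]
Constants may depend on $A$, but not on $\gamma$ or $\xi$.

We use two standard facts. By the Skoda--Tian estimate for $\eta+\omega_X$, there is $\alpha>0$ with
\begin{equation}\label{skoda}
\int_Xe^{-\alpha v}\Omega\le C\qquad\text{for all }v\in\PSH(X,\omega_\gamma),\ \sup v=0 .
\end{equation}
By Ko\l odziej's estimate, in the uniform form of \cite[Theorem A]{DGG},
\begin{equation}\label{kol}
\MA(w)=g\Omega,\quad\sup w=0,\quad\|g\|_{L^2(\Omega)}\le B\quad\Longrightarrow\quad w\ge-C(B).
\end{equation}
In particular the solution $w_\gamma$ of $\MA(w_\gamma)=\Omega$, $\sup w_\gamma=0$, given by Yau's theorem, is uniformly bounded.

\begin{Th}\label{C0}
We have $|\vp|+|F|\le C$.
\end{Th}

This is a uniform version of an estimate of Chen--Cheng \cite{CC1}; compare \cite{Liu,GP,GJSS}. We include a short proof, in the spirit of the pluripotential approach of Deruelle and Di Nezza.

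\begin{proof}
Put $\lambda=\Lambda+1$ and $u=F-\lambda\vp$. Then
\begin{equation}\label{u}
\Delta u\ge\tr_\omega\omega_\gamma-C,\qquad \Ric(\omega)\ge-\ddc u-\lambda\omega .
\end{equation}
Solve $\MA(\rho)=a^{-1}\sqrt{1+F^2}\,\mu$ with $\sup\rho=0$. The constant $a$ lies in $[1,A+3]$. With $\delta=\min(1,\alpha/4)$, the arithmetic-geometric mean inequality gives
\[
\Delta(u+\delta\rho)\ge\delta\tr_\omega(\omega_\gamma+\ddc\rho)-C\ge\delta n\big(a^{-1}\sqrt{1+F^2}\big)^{1/n}-C .
\]
So $F\le C$ at a maximum point of $u+\delta\rho$. It follows that on all of $X$
\begin{equation}\label{Fup}
F\le C-\delta\rho+\lambda(\vp-\inf\vp).
\end{equation}

Let $U=\{\vp<\inf\vp+2\}$. By \eqref{Fup} and \eqref{skoda} we have $\int_Ue^{4F}\Omega\le C$, so $\|e^F\|_{L^2(U)}\le C\Omega(U)^{1/4}$. Choose a smooth $0\le\zeta\le1$, supported in $U$ and equal to $1$ on $\{\vp\le\inf\vp+1\}$. Let $\tau=1/(1+C(2))$, with $C(2)$ from \eqref{kol}.

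Suppose that $\|\tau^{-n}\zeta e^F\|_{L^2}\le\frac12$. Then for some $b\in[\frac12,1]$ we can solve
\[
\MA(w)=(\tau^{-n}\zeta e^F+b)\Omega,\qquad\sup w=0,
\]
and $-1\le\tau w\le0$. At a minimum point of $\vp-\tau w$ we therefore have $\zeta=1$ and $\omega\ge\tau(\omega_\gamma+\ddc w)$. This gives $e^F\ge e^F+\tau^nb$, which is absurd. Hence $\Omega(U)\ge C^{-1}$, and \eqref{skoda} yields $\inf\vp\ge-C$.

Now \eqref{Fup} bounds $e^F$ in $L^4(\Omega)$, so the density of $\MA(\rho)$ is bounded in $L^2$. By \eqref{kol} the function $\rho$ is bounded, and thus $F\le C$. Finally
\[
\Delta(F+\lambda\vp-w_\gamma)\le C-\tr_\omega(\omega_\gamma+\ddc w_\gamma)\le C-ne^{-F/n},
\]
and the minimum principle gives $F\ge-C$.
\end{proof}

Since $F$ and the classes $[\omega]$ are bounded, the theorems of Guo--Phong--Song--Sturm \cite[Theorem 1.1]{GPSS1}, \cite[Theorems 2.1 and 2.2]{GPSS2} apply. They give $q>1$ and uniform constants such that, for $0<r,t\le1$,
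\begin{gather}
\|h\|_{L^{2q}(\mu)}^2\le C\int_X(|\partial h|^2+h^2)\,d\mu,\qquad \|e^{t\Delta}h\|_{L^\infty}\le C_t\|h\|_{L^1(\mu)},\label{sob}\\
\operatorname{diam}(X,\omega)\le C,\qquad \mu(B_\omega(x,r))\ge c(r)>0.\label{ball}
\end{gather}

\section{Bounds on \texorpdfstring{$\tr_\omega\eta$, $|\partial F|^2$}{the trace, the gradient of F} and the heat flow}\label{sC2}

\begin{Th}\label{C2}
We have $\eta\le C\omega$ and $|\partial F|^2\le C$. There is a smooth function $1\le Z\le C$ with
\begin{equation}\label{ric}
\Delta Z\ge C^{-1}|\Ric(\omega)|^2-C .
\end{equation}
Moreover, $\int_X|\partial\tr_\omega\chi|^2d\mu\le C\|\chi\|_{C^1}^2$ for every smooth $(1,1)$-form $\chi$ on $Y$.
\end{Th}

For $\theta=-\beta$ the first two bounds are due to Fong--Liu \cite{FL}, who adapt the integral method of \cite{CC1} and use the sign of $\theta$. We follow the same method with a convex function of $u$ as the weight, so that no sign is needed.

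Put $H=1+\tr_\omega\eta$. At each point, regard $f$ as a map to one of the fixed ambient spaces and put $P=|\nabla\partial f|^2$. The Chern--Lu formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{CL}
\begin{gathered}
\Delta H\ge P+\langle\Ric(\omega),\eta\rangle-CH^2,\qquad|\partial H|^2\le HP,\\
|\partial\tr_\omega\chi|^2\le C\|\chi\|_{C^1}^2(HP+H^3).
\end{gathered}
\end{equation}

\begin{Lemma}\label{Lp}
For every $p\ge1$ we have $\int_XH^{p}d\mu\le C_p$.
\end{Lemma}

\begin{proof}
Let $\Phi(u)=Be^{3u}$, with $B>0$ to be chosen, and $W=He^{\Phi(u)}$. By \eqref{u} and \eqref{CL} there is $C_1$, independent of $B$, with
\begin{equation}\label{logW}
\Delta\log W\ge-H^{-1}\langle\ddc u,\eta\rangle-C_1H+\Phi'(H-C_1)+3\Phi'|\partial u|^2 .
\end{equation}
Since $\eta$ is closed, its divergence is $\partial H$. Also $0\le\eta\le H\omega$. Integrating by parts and using $|\partial\log H|\le|\partial\log W|+\Phi'|\partial u|$, we get
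\begin{align*}
\int_XW^pH^{-1}\langle\ddc u,\eta\rangle\,d\mu
&\le\int_XW^p|\partial u|\big(p|\partial\log W|+2|\partial\log H|\big)d\mu\\
&\le\int_XW^p\Big(p|\partial\log W|^2+\Big(\frac{(p+2)^2}{4p}+2\Phi'\Big)|\partial u|^2\Big)d\mu .
\end{align*}
Multiply \eqref{logW} by $W^p$ and integrate. The left side becomes $-p\int W^p|\partial\log W|^2d\mu$, so
\[
\int_XW^p\Big((\Phi'-C_1)H-C_1\Phi'+\Big(\Phi'-\frac{(p+2)^2}{4p}\Big)|\partial u|^2\Big)d\mu\le0 .
\]
As $u$ is bounded, we can choose $B$ so that $\Phi'\ge C_1+1+(p+2)^2/4p$. Then $\int H^{p+1}d\mu\le C_p\int H^pd\mu$, and H\"older's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C2}]
We use an identity of Chen--Cheng \cite{CC1}, which follows from the Bochner formula and $\Ric(\omega)+\ddc F=\theta$. In a unitary frame,
\begin{multline*}
e^{-F/2}\Delta\big(e^{F/2}|\partial F|^2\big)=|F_{ij}+\tfrac12F_iF_j|^2+|F_{i\bar j}|^2+\theta_{i\bar j}F_{\bar i}F_j\\
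+\tfrac12|\partial F|^2\Delta F+2\operatorname{Re}\langle\partial\Delta F,\partial F\rangle .
\end{multline*}
Put $Z=H+e^{F/2}|\partial F|^2$. We have $|\theta|_\omega+|\Delta F|\le CH$ and $|F_{i\bar j}|^2\ge\frac12|\Ric|^2-CH^2$. We also have $\langle\Ric,\eta\rangle\ge-H|\Ric|$. By \eqref{eq} and \eqref{CL},
\[
2e^{F/2}|\partial\Delta F||\partial F|\le C\big(\sqrt{HP}+H^{3/2}\big)\sqrt Z\le\tfrac12P+CHZ .
\]
Adding the first inequality of \eqref{CL}, we obtain
\begin{equation}\label{Z}
\Delta Z\ge\tfrac12P+C^{-1}|\Ric|^2-CHZ .
\end{equation}
By Lemma \ref{Lp}, $H$ is bounded in $L^p$ for some $p>q/(q-1)$. Moser iteration with \eqref{sob} gives $\sup Z\le C\int Z\,d\mu$. The right side is bounded because $\int|\partial F|^2d\mu=-\int F\Delta F\,d\mu\le C$. So $Z\le C$, and \eqref{Z} implies \eqref{ric} and $\int P\,d\mu\le C$. The last assertion now follows from \eqref{CL}.
\end{proof}

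Inequality \eqref{ric} implies $\int_0^te^{s\Delta}|\Ric|\,ds\le C\sqrt t$ for $t\le1$. Thus the Ricci curvature satisfies a uniform Kato bound, of the kind studied by Carron \cite{Ca} and others. We need only one consequence of such a bound, and prove it directly.

\begin{Prop}\label{BE}
There is a uniform $t_0>0$ such that, for $0<t\le t_0$ and every real Lipschitz function $h$ on $X$,
\[
|\partial e^{t\Delta}h|^2\le(1+C\sqrt t)\,e^{t\Delta}|\partial h|^2 .
\]
\end{Prop}

\begin{proof}
By approximation we may assume that $h$ is smooth. Let $v=e^{s\Delta}h$, $Q=|\partial v|^2$ and $G=|v_{ij}|^2+|v_{i\bar j}|^2$. Then
\[
(\partial_s-\Delta)Q\le-G+|\Ric|Q,\qquad|\partial Q|^2\le2QG .
\]
For $0<\delta\le1/(2\sup Z)$ put $a=(1-\delta Z)^{-1}\in[1,2]$, so that $\Delta a-2|\partial a|^2/a=\delta a^2\Delta Z$. Since $2|\partial a||\partial Q|\le aG+2Q|\partial a|^2/a$, inequality \eqref{ric} gives
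\[
(\partial_s-\Delta)(aQ)\le aQ\big(|\Ric|-\delta a\Delta Z\big)\le C\delta^{-1}aQ .
\]
By the maximum principle, $Q(t)\le(1+C\delta)e^{Ct/\delta}e^{t\Delta}Q(0)$. Take $\delta=\sqrt t$.
\end{proof}

\section{Uniform bounds on the Mabuchi energy and the entropy}\label{sM}

On $X$ and on $Y$ put $M^\xi=M+E^\xi-\underline\xi E$, and let $\sigma_Y^\xi$ be the threshold of $M^\xi_Y$. We use the finite energy theory of \cite{BBGZ,BBEGZ}, working on a resolution in the case of $Y$. We recall what is needed.

\begin{enumerate}
\item[(a)] The $\eta$-psh functions on $X$ are the pullbacks of the $\beta$-psh functions on $Y$, since the fibres are connected and $Y$ is normal.
\item[(b)] Every $\beta$-psh function $\psi$ is the limit of a decreasing sequence of smooth $\beta$-psh functions $\psi_k>\psi$ on $Y$. This is due to Cho--Choi \cite{Cho}, combined with Richberg's theorem. For $\psi\in\cE$, the quantities $E$, $E^\chi$ and $\int\psi\MA(\psi)$ are continuous along such a sequence.
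\item[(c)] If $\psi\in\cE(Y,\beta)$, then $e^{-p\psi}\in L^1(\nu)$ for all $p>0$. Indeed, on a resolution $\psi$ has zero Lelong numbers \cite[Theorem 1.1]{BBEGZ}, and $\nu$ has density in $L^{1+\epsilon}$ for some $\epsilon>0$ \cite{ST}.
\item[(d)] A probability measure $\mu$ of finite entropy equals $\MA(\vp)$ for some $\vp\in\cE$, unique up to a constant. The solutions are exactly the maximizers of $E(\vp)-\int\vp\,d\mu$.
\item[(e)] Bounded $\omega_\gamma$-psh functions $\vp_0,\vp_1$ are joined by a weak geodesic $\vp_t$, which is Lipschitz in $t$ with constant $\|\vp_0-\vp_1\|_\infty$. Along it $M^\xi_\gamma$ is convex \cite{BB,BDL}, while $E(\vp_t)$ and $\sup(\vp_t-\vp_0)$ are affine \cite{Da}. Any $\vp\in\cE$ can be approximated by smooth potentials so that $J$ and $M^\xi_\gamma$ converge \cite{BDL}.
\item[(f)] Solutions of \eqref{eq} minimize $M^\xi_\gamma$ \cite{BB,BDL}. A solution exists if $M^\xi_\gamma\ge sJ-C$ for some $s>0$ \cite[Theorem 4.1]{CC2}.
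\end{enumerate}

For $\vp\le\vp'$ in $\cE(X,\omega_\gamma)$ and $\pm\chi\le\Lambda\beta$, the cocycle formula for $E^\chi$ and the definitions give
\begin{equation}\label{mono}
\begin{gathered}
|E^\chi(\vp')-E^\chi(\vp)|\le\Lambda\big(E^{\omega_\gamma}(\vp')-E^{\omega_\gamma}(\vp)\big),\\
E^{\omega_\gamma}(\vp)=(n+1)E(\vp)-\int\vp\MA(\vp).
\end{gathered}
\end{equation}
We also use the entropy inequality
\begin{equation}\label{entropy}
\int h\,d\mu\le\Ent(\mu)+\log\int e^h\,\Omega .
\end{equation}
Take $\vp'=0$ in \eqref{mono} and $h=-\alpha\vp$ in \eqref{entropy}. For $\sup\vp=0$ we find
\begin{equation}\label{basic}
|M^\xi(\vp)-\Ent(\MA(\vp))|\le CJ(\vp),\qquad J(\vp)\le\int|\vp|\MA(\vp)\le C\big(1+\Ent(\MA(\vp))\big).
\end{equation}
The constant is independent of $\gamma$, and the same inequalities hold on $Y$.

\begin{Lemma}\label{vol}
For $d\le k\le n$ we have $\int_X\eta^{n-k}\wedge\gamma^k\le C|\gamma|^{k-d}\int_X\eta^m\wedge\gamma^d$.
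\end{Lemma}

\begin{proof}
By scaling we may assume $|\gamma|=1$, and it suffices to show $V_\gamma\le C\int\eta^m\wedge\gamma^d$. Fix nonzero cut-off functions $\zeta_0,\dots,\zeta_n\in C^\infty_c(Y^\circ)$ with $\zeta_{k+1}=1$ on the support of $\zeta_k$. Let $T=\omega_\gamma+\ddc w_\gamma$. Since $w_\gamma$ is bounded and $\pm\ddc\zeta_k\le C\omega_\gamma$, integration by parts gives
\[
\int\zeta_k\,\omega_\gamma^k\wedge T^{n-k}\le C\int\zeta_{k+1}\,\omega_\gamma^{k+1}\wedge T^{n-k-1}.
\]
Hence $V_\gamma\int\zeta_0\,\Omega\le C\int\zeta_n\,\omega_\gamma^n$. The determinant of a positive Hermitian block matrix is at most the product of the determinants of its diagonal blocks. In coordinates adapted to $f$, this gives $\omega_\gamma^n\le C\eta^m\wedge\gamma^d$ over the support of $\zeta_n$.
\end{proof}

Let $v$ be a bounded $\beta$-psh function, and $\chi$ a smooth $(1,1)$-form on $Y$, not necessarily closed. Expand $(\beta_v+\gamma)^n$ and $\chi\wedge(\beta_v+\gamma)^{n-1}$ in powers of $\gamma$. The terms of degree less than $d$ vanish. By Lemma \ref{vol}, those of degree greater than $d$ have mass $O(|\gamma|V_\gamma)$. Since $n\binom{n-1}d=m\binom nd$, we obtain in total variation
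\begin{equation}\label{push}
\begin{aligned}
f_*\MA_\gamma(v)&=\MA_Y(v)+O(|\gamma|),\\
\frac n{V_\gamma}f_*\big(\chi\wedge(\beta_v+\gamma)^{n-1}\big)&=\frac m{V_Y}\chi\wedge\beta_v^{m-1}+O(|\gamma|).
\end{aligned}
\end{equation}
The errors are uniform in $v$. For closed $\chi$ we get $\underline\chi_\gamma=\underline\chi_Y+O(|\gamma|)$, and integrating along the path $tv$ gives
\begin{equation}\label{pushE}
|E_\gamma(v)-E_Y(v)|+|E^\chi_\gamma(v)-E^\chi_Y(v)|\le C|\gamma|\,\|v\|_\infty .
\end{equation}

The next result extends the compactness theorem of \cite{BBEGZ} to collapsing classes. A subscript $j$ on a functional stands for $\gamma_j$.

\begin{Prop}\label{compact}
Let $|\gamma_j|\to0$ and $\vp_j\in\cE(X,\omega_{\gamma_j})$. Suppose that $\sup\vp_j$ and the entropy of $\mu_j=\MA(\vp_j)$ are bounded. Then a subsequence converges in $L^1(X)$ to some $\psi\in\cE(Y,\beta)$. Along it $E$, $J$ and every $E^\chi$, for $\chi$ a smooth closed form on $Y$, converge to their values at $\psi$ on $Y$. Moreover
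\[
M_Y^\xi(\psi)\le\liminf M^\xi_j(\vp_j).
\]
\end{Prop}

\begin{proof}
We may assume $\sup\vp_j=0$. After passing to a subsequence, $\mu_j\to\mu$ weakly, and $\vp_j\to\psi$ in $L^1$ and almost everywhere. By (a), $\psi$ is a $\beta$-psh function with $\sup\psi=0$. Entropy is lower semicontinuous and does not increase under push-forward, so
\begin{equation}\label{lscent}
\Ent(f_*\mu)\le\Ent(\mu)\le\liminf\Ent(\mu_j).
\end{equation}
Take $\psi_k$ as in (b). By Hartogs' lemma, $\vp_j\le\psi_k$ for large $j$. So \eqref{basic} and \eqref{pushE} give
\begin{equation}\label{usc}
-C\le\limsup_jE_j(\vp_j)\le\lim_kE_Y(\psi_k)=E_Y(\psi).
\end{equation}
In particular $\psi\in\cE$.

By (c) and the theorem of Demailly--Koll\'ar \cite{DK}, $e^{-p\vp_j}\to e^{-p\psi}$ in $L^1(\Omega)$ for every $p>0$. Hence $\int e^{p|\vp_j-\psi|}\Omega\to1$. Apply \eqref{entropy} to $p|\vp_j-\psi|$ and let $p\to\infty$. This shows that $\int|\vp_j-\psi|\,d\mu_j\to0$. In the same way $\int|\psi_k-\psi|\,d\mu_j\to0$ as $k\to\infty$, uniformly in $j$. Therefore
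\begin{equation}\label{pair}
\int\vp_j\,d\mu_j\to\int\psi\,d\mu .
\end{equation}

If $v$ is a smooth $\beta$-psh function, (d) gives $E_j(v)-\int v\,d\mu_j\le E_j(\vp_j)-\int\vp_j\,d\mu_j$. In the limit,
\[
E_Y(v)-\int v\,d\mu\le\liminf E_j(\vp_j)-\int\psi\,d\mu .
\]
Taking $v=\psi_k$ and using \eqref{usc}, we find $E_j(\vp_j)\to E_Y(\psi)$. By (b), the same inequality then shows that $\psi$ maximizes $E_Y(v)-\int v\,d\mu$ on $\cE(Y,\beta)$. Thus $\MA_Y(\psi)=f_*\mu$.

Finally, by \eqref{mono}, \eqref{push}, \eqref{pushE} and \eqref{pair}, the quantity $\limsup_j|E_j^\chi(\psi_k)-E_j^\chi(\vp_j)|$ is at most a fixed multiple of
\[
(n+1)\big(E_Y(\psi_k)-E_Y(\psi)\big)-\int\psi_k\MA_Y(\psi_k)+\int\psi\MA_Y(\psi).
\]
This tends to zero as $k\to\infty$, so $E^\chi_j(\vp_j)\to E_Y^\chi(\psi)$. Together with \eqref{lscent}, this proves the last assertion.
\end{proof}

Let $\psi\in\cE(Y,\beta)$ have $\sup\psi=0$, and suppose that $\MA_Y(\psi)=g\nu$ has finite entropy. Define its \emph{lift} $\psi^\gamma\in\cE(X,\omega_\gamma)$ by
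\[
\MA_\gamma(\psi^\gamma)=(g\circ f)\,\Omega,\qquad\sup\psi^\gamma=0 .
\]
For example, $w_\gamma$ is the lift of the solution $w_Y$ of $\MA_Y(w_Y)=\nu$. Lifting preserves the entropy. By the preceding proof and the uniqueness in (d), as $|\gamma|\to0$,
\begin{equation}\label{lift}
\psi^\gamma\to\psi\ \text{ in }L^1,\qquad J_\gamma(\psi^\gamma)\to J_Y(\psi),\qquad M^\xi_\gamma(\psi^\gamma)\to M^\xi_Y(\psi).
\end{equation}

We now combine compactness with geodesic convexity, as is done for non-collapsing families in \cite{PTT,BJT}.

\begin{Lemma}\label{slope}
Let $\psi_0\in\cE(Y,\beta)$ satisfy $\sup\psi_0=0$ and $\MA_Y(\psi_0)\le C\nu$. There is $C_0$ with the following property. Suppose that $R>0$ and $s\in\mathbb R$ satisfy
\[
M_Y^\xi(\psi)>M^\xi_Y(\psi_0)+sR\qquad\text{whenever }|J(\psi)-R|\le C_0 .
\]
Then there are $s'>s$ and $C'$ such that $M^\xi_\gamma\ge s'J-C'$ for all small $|\gamma|$.
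\end{Lemma}

\begin{proof}
By \eqref{kol} there is $C_0$ with $-C_0\le\psi_0^\gamma\le0$ for all $\gamma$. The functional
\[
N(\vp)=\sup(\vp-\psi_0^\gamma)-E(\vp)+E(\psi_0^\gamma)
\]
satisfies $|N-J|\le C_0$. By (e) it is linear along geodesics starting at $\psi_0^\gamma$.

We claim that, for some $s'>s$ and all small $|\gamma|$,
\[
M^\xi_\gamma(\vp)\ge M^\xi_\gamma(\psi_0^\gamma)+s'R\qquad\text{whenever }N(\vp)=R .
\]
Otherwise \eqref{lift} gives $|\gamma_j|\to0$ and $\vp_j$ with $\sup\vp_j=0$, $N(\vp_j)=R$ and $\limsup M^\xi_j(\vp_j)\le M^\xi_Y(\psi_0)+sR$. Their entropy is bounded by \eqref{basic}. The limit provided by Proposition \ref{compact} then contradicts the hypothesis.

By convexity, the claim gives $M^\xi_\gamma(\vp)\ge M^\xi_\gamma(\psi_0^\gamma)+s'N(\vp)$ for bounded $\vp$ with $N(\vp)\ge R$. If $N(\vp)\le R$, we use $M^\xi_\gamma\ge-CJ$ instead. The resulting inequality extends to $\cE$ by (e).
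\end{proof}

\begin{Th}\label{exist}
\begin{enumerate}
\item For every $s<\sigma^\xi_Y$ there is $C$ such that $M^\xi_\gamma\ge sJ-C$ for all small $|\gamma|$.
\item If $\sigma_Y^\xi>0$, then \eqref{eq} is solvable for small $|\gamma|$, and $J$ is uniformly bounded on the solutions.
\item Let $\vp_j$ solve \eqref{eq}, with $|\gamma_j|\to0$ and $J(\vp_j)$ bounded. Then a subsequence converges to a minimizer $\psi$ of $M^\xi_Y$, and $\Ent(\MA(\vp_j))\to\Ent(\MA_Y(\psi))<\infty$ along it.
\end{enumerate}
\end{Th}

\begin{proof}
For (1), apply Lemma \ref{slope} with $\psi_0=w_Y$ and $R$ large. By (f) and \eqref{basic}, every solution of \eqref{eq} satisfies $M^\xi_\gamma(\vp)\le M^\xi_\gamma(w_\gamma)\le C$. So (2) follows from (1) and (f). In (3), the same inequality and \eqref{basic} bound the entropy. Let $\psi$ be given by Proposition \ref{compact}. For every $v$ of finite entropy with $\sup v=0$,
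\[
M^\xi_Y(\psi)\le\liminf M^\xi_j(\vp_j)\le\limsup M^\xi_j(\vp_j)\le\lim M^\xi_j(v^{\gamma_j})=M^\xi_Y(v).
\]
Hence $\psi$ is a minimizer. The choice $v=\psi$ shows that the Mabuchi energies converge, and therefore so do the entropies.
\end{proof}

\section{Upper bound on the coercivity threshold}\label{sU}

The threshold $\sigma_\gamma$ is determined by potentials of large energy with $\gamma$ fixed. So \eqref{lift} does not bound it from above, and we need a quantitative version.

By Kodaira's lemma on a resolution, there is a $\beta$-psh function $\ell\le0$ on $Y$ which is smooth on $Y^\circ$ and has logarithmic poles along $Y\setminus Y^\circ$. This does not require projectivity, and we will use $\ell$ again later. In the rest of this section $X$ and $Y$ are projective. Write $\Omega=\int\Omega_y\,d\nu(y)$, where for $y\in Y^\circ$ the measure $\Omega_y$ is the Ricci-flat volume form of mass one on the fibre $X_y$.

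\begin{Lemma}\label{fibre}
For all $y\in Y^\circ$ and $v\in\PSH(X_y,\omega_X)$ we have
\[
\sup v-\int_{X_y}v\,\Omega_y\le C(1-\ell(y)).
\]
\end{Lemma}

For one-parameter degenerations, compare \cite{Li}.

\begin{proof}
We may assume that $d\ge1$, that $X\subset\mathbb P^N$ with $\omega_X$ the Fubini--Study metric, and that $\sup v=v(x)=0$. By the \L ojasiewicz inequality, a positive semi-algebraic function on $Y^\circ$ which is locally bounded away from zero is at least $C^{-1}e^{C\ell}$. Applied to the minimum of the Jacobian of $f$ on $X_y$, this gives $\Omega_y\le Ce^{-C\ell(y)}\omega_X^d$.

Fix $k$ large. The metric $h_{FS}^ke^{-v}\Omega_y$ on $\mathcal O(k)-K_{X_y}$ has curvature at least $(k-1)\omega_X$. Apply the Ohsawa--Takegoshi--Manivel theorem \cite{De}, using $d$ linear forms that cut out the linear subspace orthogonal to $X_y$ at $x$. Its constant does not depend on $y$. We obtain $s\in H^0(X_y,\mathcal O(k))$ with $|s(x)|=1$ and
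\[
\int_{X_y}|s|^2e^{-v}\Omega_y\le C\,\frac{\Omega_y}{\omega_X^d}(x)\le Ce^{-C\ell(y)} .
\]
This bound persists when we rescale $s$ so that $\sup|s|=1$. By Jensen's inequality, $\int(\log|s|^2-v)\Omega_y\le C(1-\ell(y))$. By Jensen's inequality again, it now suffices to prove, for some fixed $c>0$,
\begin{equation}\label{neg}
\int_{X_y}|s|^{-c}\omega_X^d\le Ce^{-C\ell(y)} .
\end{equation}

For $k$ large, the spaces $H^0(X_y,\mathcal O(k))$ form a vector bundle over $Y^\circ$ and consist of restrictions of polynomials. Let $D$ be the degree of $X_y$. Call an orthogonal projection $\pi:\mathbb P^N\dashrightarrow\mathbb P^d$ admissible if its centre has distance at least $r_0$ from $X_y$. By compactness of the Chow variety we can fix $r_0>0$ so that, for every $y$, the admissible projections contain a ball of fixed radius in the space of all projections. The average of $\pi^*\omega_{FS}^d$ over this ball is at least $C^{-1}\omega_X^d$ on $X_y$.

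For admissible $\pi$, let $N_\pi s$ be the product of the values of $s$ over the fibres of $\pi|_{X_y}$. It is a homogeneous polynomial of degree $kD$, and it is nonzero because $X_y$ is irreducible. Since $\sup|s|=1$, we have $|N_\pi s|\circ\pi\le C|s|$. With $c=1/(kD)$ it follows that
\[
\int_{X_y}|s|^{-c}\pi^*\omega_{FS}^d\le C\int_{\mathbb P^d}|N_\pi s|^{-c}\omega_{FS}^d\le C\big(\sup|N_\pi s|\big)^{-c}.
\]
Consider the infimum of $\sup|N_\pi s|$ over all admissible $\pi$ and all $s$ with $\sup_{X_y}|s|=1$. It is a semi-algebraic function of $y$, and by compactness it is locally bounded away from zero on $Y^\circ$. So it is at least $C^{-1}e^{C\ell}$. Averaging over $\pi$ proves \eqref{neg}.
\end{proof}

Put $I(\vp_1,\vp_2)=\int(\vp_1-\vp_2)(\MA(\vp_2)-\MA(\vp_1))$ and $a=2^{-n}$. We use the following estimate of Boucksom--Jonsson \cite{BJ}, which refines \cite[Lemma 5.8]{BBGZ}; see also \cite[Section 1]{BJT}. If $J(\vp_i)\le R$ for $1\le i\le4$, then
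\[
\Big|\int(\vp_1-\vp_2)\big(\MA(\vp_3)-\MA(\vp_4)\big)\Big|\le C_nI(\vp_1,\vp_2)^aR^{1-a}.
\]
Suppose that $R\geq1$ and $\sup\vp_1=\sup\vp_2=0$, and let $\vp'=\max(\vp_1,\vp_2)$. Then $I(\vp_1,\vp_2)=I(\vp',\vp_1)+I(\vp',\vp_2)$. Apply the estimate to the two pairs $(\vp',\vp_i)$ with $\vp_4=w_\gamma$. Since $\int|\vp_1-\vp_2|\Omega\le C$, we get
\begin{equation}\label{holder}
\int|\vp_1-\vp_2|\MA(\vp_3)\le C+CI(\vp_1,\vp_2)^aR^{1-a}.
\end{equation}
This has two consequences, both valid on $Y$ as well. First, the mixed Monge--Amp\`ere measures of $\vp_1,\vp_2,0$ are dominated by $C\MA((\vp_1+\vp_2)/3)$. Hence
\begin{equation}\label{close}
|E(\vp_1)-E(\vp_2)|+|E^\theta(\vp_1)-E^\theta(\vp_2)|\le C+CI(\vp_1,\vp_2)^aR^{1-a}.
\end{equation}
Second, let $\sup\vp=0$, $\mu=\MA(\vp)$ and $T=1+\Ent(\mu)$. Then for every Borel set $B$
\begin{equation}\label{tail}
\int_B|\vp|\,d\mu\le C\mu(B)^aT .
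\end{equation}
To see this, note that $1_B\mu/\mu(B)$ has entropy at most $CT/\mu(B)$. Let $\vp_3$ be its potential. By \eqref{basic} we can apply \eqref{holder} with $\vp_1=\vp$, $\vp_2=0$, $R=CT/\mu(B)$ and $I(\vp,0)\le CT$.

\begin{Th}\label{quant}
Let $\psi\in\cE(Y,\beta)$ have $\sup\psi=0$ and $T=1+\Ent(\MA_Y(\psi))<\infty$. With $b=a^2/2$,
\[
|M_\gamma(\psi^\gamma)-M_Y(\psi)|+|J_\gamma(\psi^\gamma)-J_Y(\psi)|\le C+C|\gamma|^bT .
\]
Consequently $\limsup_{|\gamma|\to0}\sigma_\gamma\le\sigma_Y$.
\end{Th}

\begin{proof}
Write $\ve=|\gamma|$, $\vp=\psi^\gamma$, $\mu=\MA_Y(\psi)$ and $\tilde\mu=\MA_\gamma(\vp)=\int\Omega_y\,d\mu(y)$. Put
\[
L=T/\sqrt\ve,\qquad v=\max(\psi,-L),\qquad B=\{\psi\le-L\}.
\]
By \eqref{basic}, $\mu(B)\le C\sqrt\ve$. So \eqref{tail} gives
\[
I_Y(\psi,v)\le\int_B|\psi|\,d\mu\le C\ve^{a/2}T .
\]

We claim that $I_\gamma(\vp,v)$ satisfies the same bound. The measures $\MA_Y(v)$ and $\mu$ agree outside $B$, and $v$ is constant on $B$. Thus $\int v\MA_Y(v)=\int v\,d\mu$, and \eqref{push} gives
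\[
\int v\,\big(\tilde\mu-\MA_\gamma(v)\big)\le C\ve L=C\sqrt\ve\,T .
\]
The term of degree $d$ in $\gamma$ in $\MA_\gamma(v)$ pushes forward to $(1-\ve')\MA_Y(v)$, where $0\le\ve'\le C\ve$. Now $\vp\le0$, and $\vp/\ve$ is $\omega_X$-psh on almost every fibre. So Lemma \ref{fibre} gives
\begin{align*}
\int\vp\MA_\gamma(v)&\le(1-\ve')\int_{Y\setminus B}\sup_{X_y}\vp\,d\mu(y)\\
&\le(1-\ve')\int_{X\setminus f^{-1}(B)}\vp\,d\tilde\mu+C\ve\int_Y(1-\ell)\,d\mu .
\end{align*}
The last integral is at most $CT$, by \eqref{skoda} and \eqref{entropy}. With \eqref{basic} and \eqref{tail} we conclude that $\int\vp\,(\MA_\gamma(v)-\tilde\mu)\le C\ve^{a/2}T$. This proves the claim.

By \eqref{pushE}, the values of $E$ and $E^\theta$ at $v$ on $X$ and on $Y$ differ by at most $C\sqrt\ve\,T$. In particular $J\le CT$ at $\vp$, $\psi$ and $v$. Apply \eqref{close} to $(\vp,v)$ on $X$ and to $(\psi,v)$ on $Y$. Since $\Ent(\tilde\mu)=\Ent(\mu)$ and $\underline\theta_\gamma=\underline\theta_Y+O(\ve)$, this proves the first assertion.

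Let $s>\sigma_Y$. There are $\psi_i$ with $M_Y(\psi_i)-sJ(\psi_i)\to-\infty$. By \eqref{basic}, $J(\psi_i)\to\infty$ and $\Ent(\MA_Y(\psi_i))\le C_sJ(\psi_i)$. Testing $M_\gamma$ on the lifts $\psi_i^\gamma$ gives $\sigma_\gamma\le s+C_s|\gamma|^b$ for small $|\gamma|$.
\end{proof}

\section{Regularity and uniqueness of twisted cscK metrics}\label{sY}

By a \emph{convergent sequence of solutions} we mean metrics $\omega_j=\omega_{\gamma_j}+\ddc\vp_j$ as in Theorem \ref{exist}(3), with $\vp_j\to\psi$. The estimates of Sections \ref{sC0} and \ref{sC2} hold along such a sequence. We write $\mu_j=\MA(\vp_j)=e^{F_j}\Omega$.

\begin{Lemma}\label{functions}
Along a convergent sequence of solutions, let $h_j$ be uniformly bounded real Lipschitz functions on $X$ with $\int|\partial h_j|_{\omega_j}^2d\mu_j\le C$. Then a subsequence converges in $L^1(\Omega)$ to the pullback of a function $h$ on $Y$. If $|\partial h_j|^2_{\omega_j}\le L$, then $h\in W^{1,2}_{\mathrm{loc}}(Y^\circ)$ and $\sqrt{-1}\partial h\wedge\bar\partial h\le L\beta_\psi$ on $Y^\circ$.
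\end{Lemma}

\begin{proof}
For a smooth $(1,0)$ vector field $W$ on $X$ we have
\[
\Big(\int|Wh_j|\,\Omega\Big)^2\le C\int|W|^2_{\omega_j}\Omega .
\]
The right side converges, since $\omega_j\to f^*\beta_\psi$ as currents. So $h_j$ is bounded in $W^{1,1}(X)$, and a subsequence converges in $L^1$. If $W$ is tangent to the fibres and compactly supported in $X^\circ$, the right side tends to zero. Hence the limit is constant on almost every fibre. For the last assertion, pass to the limit in $\int|Wh_j|^2\Omega\le L\int|W|_{\omega_j}^2\Omega$.
\end{proof}

We call a minimizer $\psi$ of $M_Y^\xi$, with $\sup\psi=0$ and $\MA_Y(\psi)=e^F\nu$, \emph{$C$-regular} if
\begin{equation}\label{regular}
|\psi|+|F|\le C,\qquad\beta\le C\beta_\psi,\qquad\sqrt{-1}\partial F\wedge\bar\partial F\le C\beta_\psi\ \text{ on }Y^\circ .
\end{equation}
Along a convergent sequence of solutions, Lemma \ref{functions} applies to $F_j$. Since $f_*\mu_j\to\MA_Y(\psi)$, it shows that $F_j\to F$ in $L^1(\Omega)$. By Theorems \ref{C0}, \ref{C2} and \ref{exist}(3), the limit $\psi$ is $C$-regular, with $C$ depending only on a bound for $\Ent(\MA_Y(\psi))$.

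\begin{Lemma}\label{smooth}
A $C$-regular minimizer is bounded in $C^{2,\alpha'}_{\mathrm{loc}}(Y^\circ)$, for some $\alpha'>0$, in terms of $C$. If $\xi=0$, it is bounded in $C^\infty_{\mathrm{loc}}(Y^\circ)$ in terms of $C$, and it solves \eqref{twisted}.
\end{Lemma}

\begin{proof}
Write $\beta_\psi=C^{-1}\beta+T$, where $T\ge0$ has bounded potentials. Then $\beta_\psi^m\ge mC^{1-m}T\wedge\beta^{m-1}$. So $\beta_\psi$ is locally bounded on $Y^\circ$, and $F$ is locally Lipschitz. The first assertion now follows from the $C^{2,\alpha'}$ estimate of \cite{Wa} for weak solutions with bounded Laplacian and positive H\"older density.

Let $\xi=0$ and $v\in C_c^\infty(Y^\circ)$. Then $\psi+tv$ is $\beta$-psh for small $|t|$. Differentiating $M_Y$ at $t=0$ gives
\[
\int_Y\big(F\,\Delta_{\beta_\psi}v-v\tr_{\beta_\psi}\theta+\underline\theta_Yv\big)\beta_\psi^m=0 .
\]
Since $\beta_\psi^{m-1}$ is closed, $F$ is a weak solution of an equation in divergence form with H\"older coefficients. So $F\in C^{1,\alpha'}_{\mathrm{loc}}$. Schauder estimates for this equation and for the Monge--Amp\`ere equation, applied in turn, give the higher bounds. The equation $\Delta_{\beta_\psi} F=\tr_{\beta_\psi}\theta-\underline\theta_Y$ is \eqref{twisted}.
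\end{proof}

The perturbation in the next proof follows Berman--Darvas--Lu \cite{BDL2}.

\begin{Prop}\label{allreg}
Every minimizer $\psi$ of $M_Y$ with $\sup\psi=0$ is $C$-regular, with $C$ depending only on a bound for $J(\psi)$.
\end{Prop}

\begin{proof}
Take $\psi_k$ as in (b). Put $\xi_k=s_k\beta_{\psi_k}$, with $s_k>0$ so small that $\|\xi_k\|_{C^1}\le1$. Up to an additive constant $M_Y^{\xi_k}=M_Y+s_kD_k$, where
\[
D_k(v)=E(v)-E(\psi_k)-\int(v-\psi_k)\MA(v),\qquad\tfrac1{m+1}I(v,\psi_k)\le D_k(v)\le I(v,\psi_k).
\]
Since $M_Y$ is bounded below and $I(v,\psi_k)\ge J(v)-C_k$, we have $\sigma_Y^{\xi_k}>0$. By Theorem \ref{exist}, $M_Y^{\xi_k}$ has a minimizer $v_k$ which is the limit of a convergent sequence of solutions.

From $M_Y^{\xi_k}(v_k)\le M_Y^{\xi_k}(\psi)$ and $M_Y(\psi)\le M_Y(v_k)$ we get $D_k(v_k)\le D_k(\psi)\to0$. By the quasi-triangle inequality for $I$, we have $I(v_k,\psi)\to0$. Therefore $v_k\to\psi$ in $L^1$ and $J(v_k)\to J(\psi)$; see \cite[Sections 1 and 2]{BBEGZ}. By \eqref{basic}, for large $k$,
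\[
\Ent(\MA(v_k))\le M_Y^{\xi_k}(w_Y)+CJ(v_k)\le C(1+J(\psi)).
\]
So the $v_k$ satisfy \eqref{regular} uniformly. By Lemma \ref{smooth} they converge in $C^2_{\mathrm{loc}}(Y^\circ)$, and \eqref{regular} passes to the limit.
\end{proof}

We next fix cut-off functions. Let $h:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. For $R\ge1$ put
\[
\zeta_R=h(e^{\ell/R})\in C^\infty_c(Y^\circ),\qquad T_R=2\beta/R+\ddc e^{\ell/R}.
\]
Then $\zeta_R=1$ on any given compact subset of $Y^\circ$ once $R$ is large. Since $T_R\ge\beta/R+\sqrt{-1}\partial e^{\ell/R}\wedge\bar\partial e^{\ell/R}$, we have
\begin{equation}\label{cut}
\pm\ddc\zeta_R\le CT_R,\qquad\sqrt{-1}\partial\zeta_R\wedge\bar\partial\zeta_R\le CT_R .
\end{equation}

The following is the analogue on $Y$ of the uniqueness theorem of Berman--Berndtsson \cite{BB}.

\begin{Prop}\label{unique}
Any two twisted cscK metrics in $[\beta]$ are related by the flow of a holomorphic vector field on $Y$ that lies in the kernel of $\WP$. If $\sigma_Y>0$, they coincide.
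\end{Prop}

\begin{proof}
Let $\psi_0,\psi_1$ be minimizers with supremum zero.

\emph{Step 1: a geodesic of minimizers.} Choose $|\gamma_j|\to0$ and join the lifts $\psi_0^{\gamma_j},\psi_1^{\gamma_j}$ by weak geodesics $\vp_{t,j}$. By Proposition \ref{allreg}, \eqref{kol} and (e), these are uniformly bounded and uniformly Lipschitz in $t$. By convexity and \eqref{lift}, $M_j(\vp_{t,j})\le\min M_Y+o(1)$. After passing to a subsequence, $\vp_{t,j}\to\psi_t$ in $L^1$ for every $t$. By Proposition \ref{compact}, each $\psi_t$ is a minimizer and $E_Y(\psi_t)$ is affine.

Let $\Sigma=\{0<\operatorname{Re}\tau<1\}/\sqrt{-1}\mathbb Z$ and $t=\operatorname{Re}\tau$. Put $\Psi(y,\tau)=\psi_t(y)$ and $\Theta=\beta+\ddc\Psi\ge0$ on $Y\times\Sigma$. Write $\omega_t=\beta_{\psi_t}$ and $\MA(\psi_t)=e^{F_t}\nu$. By Proposition \ref{allreg}, the function $F(y,\tau)=F_t(y)$ is bounded. For $\kappa\in C_c^\infty(0,1)$, the usual second variation formulas for bounded subgeodesics read
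\[
(m+1)V_Y\int_\Sigma E(\psi_t)\ddc\kappa=\int\kappa\,\Theta^{m+1},\qquad
V_Y\int_\Sigma E^\theta(\psi_t)\ddc\kappa=\int\kappa\,\theta\wedge\Theta^m .
\]
As $E(\psi_t)$ is affine and $M_Y(\psi_t)$ is constant, we obtain
\begin{equation}\label{affine}
\Theta^{m+1}=0,\qquad\int F\,\ddc\kappa\wedge\Theta^m=\int\kappa\,\theta\wedge\Theta^m .
\end{equation}

\emph{Step 2: smoothness.} The $\psi_t$ are bounded in $C^\infty_{\mathrm{loc}}(Y^\circ)$ and solve \eqref{twisted}. So $\psi_t-\psi_s$ solves a homogeneous linear elliptic equation of order four, with locally uniformly controlled coefficients. Interior estimates give, for compact $K\subset Y^\circ$,
\[
\|\psi_t-\psi_s\|_{C^k(K)}\le C_{k,K}\|\psi_t-\psi_s\|_\infty\le C_{k,K}|t-s| .
\]
Mollifying in $t$, we see that $\Theta^{m+1}=0$ means $\ddot\psi_t=|\partial\dot\psi_t|^2_{\omega_t}$ in the sense of distributions. It follows by induction that $\Psi$ is smooth on $Y^\circ\times[0,1]$.

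\emph{Step 3: the vector field.} Define a $(1,0)$ vector field $U_t$ on $Y^\circ$ by $\iota_{U_t}\omega_t=\sqrt{-1}\,\bar\partial\dot\psi_t$. The kernel of $\Theta$ is spanned by $\partial_\tau-\frac12U_t$, and $\ddc F-\theta=\ddc\log\det\omega_t+\WP$. The standard formula for $\ddc\log\det\omega_t$ along the Monge--Amp\`ere foliation gives
\[
(\ddc F-\theta)\wedge\Theta^m=\tfrac14\big(|\bar\partial U_t|^2_{\omega_t}+|U_t|^2_{\WP}\big)\,\omega_t^m\wedge\sqrt{-1}\,d\tau\wedge d\bar\tau=:Q\ge0 .
\]
For $\kappa\ge0$ we therefore have
\begin{equation}\label{Q}
\int\zeta_R\kappa\,Q=\int F\,\ddc(\zeta_R\kappa)\wedge\Theta^m-\int\zeta_R\kappa\,\theta\wedge\Theta^m .
\end{equation}
For any $\kappa_1\in C_c^\infty(0,1)$, as $R\to\infty$,
\[
\int\kappa_1T_R\wedge\Theta^m=\frac2R\int\kappa_1\beta\wedge\Theta^m+\int(e^{\ell/R}-1)\,\ddc\kappa_1\wedge\Theta^m\to0,
\]
because $\Theta^m$ puts no mass on analytic sets. Since $F$ is bounded, \eqref{cut} and the Cauchy--Schwarz inequality show that the terms in \eqref{Q} containing derivatives of $\zeta_R$ tend to zero. The remaining terms cancel in the limit, by \eqref{affine}. Hence $Q=0$. That is, $U_t$ is holomorphic and $\iota_{U_t}\WP=0$.

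Differentiating the definition of $U_t$ now gives $\iota_{\dot U_t}\omega_t=\sqrt{-1}\,\bar\partial(\ddot\psi_t-U_t\dot\psi_t)=0$. So $U=U_t$ is independent of $t$. It is bounded, since
\[
|U|_\beta^2\le C\int_0^1|U|^2_{\omega_t}dt=C(\dot\psi_1-\dot\psi_0)\le C .
\]
By normality $U$ extends to $Y$. Let $G_t$ be the group of automorphisms generated by $\operatorname{Re}U$. It preserves the smooth locus, in which $Y\setminus Y^\circ$ has real codimension at least two. So almost every orbit stays in $Y^\circ$. We have $\mathcal L_{\operatorname{Re}U}\omega_t=\dot\omega_t$ and $\mathcal L_{\operatorname{Re}U}\WP=0$. By continuity, for $0\le t\le1$,
\[
G_t^*\omega_0=\omega_t,\qquad G_t^*\WP=\WP\qquad\text{on }Y^\circ\cap G_t^{-1}(Y^\circ).
\]
This proves the first assertion.

\emph{Step 4: the coercive case.} Fix $t\in[0,1]$. The bounded functions $b=\psi_t-\psi_0\circ G_t$ and $g=F_t-F_0\circ G_t$ satisfy
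\[
G_t^*\beta=\beta+\ddc b,\qquad G_t^*\nu=e^g\nu,\qquad G_t^*\theta=\theta-\ddc g
\]
on a Zariski open set. So they extend smoothly to a resolution. Such a change of the reference data alters the Mabuchi energy only by a constant. Thus $v\mapsto v\circ G_t+b$ is a bijection of $\cE(Y,\beta)$ that changes $M_Y$ by a constant. It follows that $G_t^*$ permutes the twisted cscK metrics, first for $t\in[0,1]$ and then for all $t\in\mathbb R$.

If $\sigma_Y>0$, then $J$ is bounded on the minimizers. By Proposition \ref{allreg}, the measure $\mu_0=\MA(\psi_0)$ satisfies $(G_t)_*\mu_0\ge C^{-1}\mu_0$ for all $t$. Since $(\operatorname{Re}U)\dot\psi_0=|U|^2_{\omega_0}$, for every $L>0$ we get
\[
2\sup|\dot\psi_0|\ge\int(\dot\psi_0\circ G_L-\dot\psi_0)\,d\mu_0=\int_0^L\!\!\int|U|_{\omega_0}^2\circ G_t\,d\mu_0\,dt\ge\frac LC\int|U|^2_{\omega_0}d\mu_0 .
\]
Hence $U=0$ and $\omega_0=\omega_1$.
\end{proof}

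\section{Convergence}\label{sGH}

Fix a convergent sequence of solutions with $\xi=0$. Let $\omega_Y=\beta_\psi$ be its limit and $\mu_Y=\MA_Y(\psi)=e^F\nu$. Recall that $F_j\to F$ in $L^1(\Omega)$. We write $\Delta_j$ and $\Delta_Y$ for the Laplacians of $\omega_j$ and $\omega_Y$.

\begin{Lemma}\label{gradconv}
If $v$ is Lipschitz with compact support in $Y^\circ$, then $|\partial v|^2_{\omega_j}\to|\partial v|^2_{\omega_Y}$ in $L^1(\Omega)$.
\end{Lemma}

\begin{proof}
Since $\eta\le C\omega_j$, we may approximate $v$ in $W^{1,2}$ and assume that it is smooth. As $|\partial v|^2=\frac12\Delta v^2-v\Delta v$, it suffices to prove $\Delta_jv\to\Delta_Yv$ in $L^1$ for all $v\in C_c^\infty(Y^\circ)$.

By Theorem \ref{C2}, Lemma \ref{functions} applies to $\Delta_jv$. So this sequence is precompact in $L^1$, and its limit points are functions on $Y$. To identify them, let $v'\in C^\infty_c(Y^\circ)$, take $\psi_k$ as in (b), and put $\omega_{j,k}=\omega_{\gamma_j}+\ddc\psi_k$. Then
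\begin{multline*}
\int v'\Delta_jv\,d\mu_j-\frac n{V_{\gamma_j}}\int v'\ddc v\wedge\omega_{j,k}^{n-1}\\
=\frac n{V_{\gamma_j}}\sum_{l=0}^{n-2}\int(\vp_j-\psi_k)\,\ddc v'\wedge\ddc v\wedge\omega_j^l\wedge\omega_{j,k}^{n-2-l}.
\end{multline*}
For large $j$ we have $\vp_j\le\psi_k$, and $\pm\ddc v,\pm\ddc v'\le C\omega_j$. So the right side is at most $C(E_j(\psi_k)-E_j(\vp_j))$ in absolute value. Let $j\to\infty$, using \eqref{push}, \eqref{pushE} and Proposition \ref{compact}. Then let $k\to\infty$. We obtain
\[
\int v'\Delta_jv\,d\mu_j\to\frac m{V_Y}\int v'\ddc v\wedge\omega_Y^{m-1}=\int v'\Delta_Yv\,d\mu_Y .
\]
Thus $\Delta_Yv$ is the only limit point.
\end{proof}

Let $d_j$ and $d_Y$ be the length metrics of $(X,\omega_j)$ and $(Y^\circ,\omega_Y)$. We scale both by the same universal factor, so that $h$ is $1$-Lipschitz exactly when $|\partial h|\le1$.

\begin{Prop}\label{dist}
If $f(x_j)\to y\in Y^\circ$ and $f(x_j')\to y'\in Y^\circ$, then $d_j(x_j,x_j')\to d_Y(y,y')$.
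\end{Prop}

As in \cite{FL}, the lower bound comes from lifting Lipschitz functions to $X$. Here Proposition \ref{BE} provides the lift, so no prior knowledge of the geometry of the limit is needed.

\begin{proof}
\emph{Upper bound.} Let $h_j=d_j(x_j,\cdot)$. By \eqref{ball} and Lemma \ref{functions}, every subsequence has a further subsequence converging in $L^1$ to a $1$-Lipschitz function $h$ on $(Y^\circ,d_Y)$. Suppose that $f(z_j)\to z\in Y^\circ$. The ball $B_{d_j}(z_j,r)$ has measure at least $c(r)$. Since $\eta\le C\omega_j$, its image lies in the $\beta$-ball of radius $Cr$ about $f(z_j)$. Averaging $|h_j-h|$ over it and letting $r\to0$ after $j\to\infty$, we find $h_j(z_j)\to h(z)$. Hence $d_j(x_j,x_j')\to h(y')-h(y)\le d_Y(y,y')$ along the subsequence.

\emph{Lower bound.} Let $L=d_Y(y,y')$, $v=\min(d_Y(y,\cdot),L)$ and $v_R=\zeta_Rv$. By \eqref{cut},
\[
\int|\partial\zeta_R|^2_{\omega_Y}d\mu_Y\le C\int T_R\wedge\omega_Y^{m-1}\le C/R .
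\]
Since $|\partial v_R|\le1+L|\partial\zeta_R|$, it follows that $\epsilon_R=\int(|\partial v_R|_{\omega_Y}^2-1)_+d\mu_Y\to0$. Put $u_j=e^{t\Delta_j}v_R$ with $t\le t_0$. Proposition \ref{BE}, \eqref{sob} and Lemma \ref{gradconv} give
\begin{equation}\label{lip}
\limsup_j\,\sup_X|\partial u_j|^2_{\omega_j}\le(1+C\sqrt t)(1+C_t\epsilon_R).
\end{equation}

Fix $\delta>0$. Choose smooth functions $b,b'\ge0$ on $Y$ with $b(y)=b'(y')=0$, which equal $L$ outside small neighbourhoods of $y$ and $y'$ respectively. If these neighbourhoods are small enough, then for all large $R$
\[
L-\delta-b'\le v_R\le\delta+b .
\]
Because $\eta\le C\omega_j$, we have $|\Delta_jb|+|\Delta_jb'|\le C_\delta$. So the maximum principle gives
\[
\liminf_j\big(u_j(x_j')-u_j(x_j)\big)\ge L-2\delta-2C_\delta t .
\]
Compare this with \eqref{lip}. Letting $R\to\infty$, then $t\to0$, and then $\delta\to0$, we obtain $\liminf d_j(x_j,x_j')\ge L$.
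\end{proof}

\begin{Th}\label{GH}
The completion $\widehat Y$ of $(Y^\circ,d_Y)$ is compact, and $(X,d_j)\to\widehat Y$ in the Gromov--Hausdorff topology.
\end{Th}

\begin{proof}
Given $r>0$, choose a compact set $K\subset Y^\circ$ so large that $\mu_j(X\setminus f^{-1}(K))<c(r)$ for all $j$. This is possible since $\mu_j\le C\Omega$. By \eqref{ball}, $f^{-1}(K)$ is $r$-dense in $(X,d_j)$. By Proposition \ref{dist}, $K$ is then $r$-dense in $(Y^\circ,d_Y)$. So $\widehat Y$ is compact. The same proposition shows that the distortion of $f:(f^{-1}(K),d_j)\to(K,d_Y)$ tends to zero. Hence $\limsup d_{GH}((X,d_j),\widehat Y)\le2r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\sigma_Y>0$. By Theorem \ref{exist}, the cscK metrics exist, and every sequence of them with $|\gamma_j|\to0$ has a subsequence converging to a twisted cscK metric. This limit is unique by Proposition \ref{unique}. So the whole family converges as currents, and in the Gromov--Hausdorff topology by Theorem \ref{GH}. This proves (1).

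The statements about thresholds in (2) are Theorem \ref{exist}(1) and Theorem \ref{quant}. If $\sigma_\gamma<0$, then $M_\gamma$ is unbounded below, and by (f) there is no cscK metric in $[\omega_\gamma]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Suppose that $M_Y$ has a unique minimizer $\psi_0$ with $\sup\psi_0=0$. Its density is bounded by Proposition \ref{allreg}. So Lemma \ref{slope} applies with $s=0$ and $R>J(\psi_0)+C_0$. It gives $M_\gamma\ge s'J-C$ with $s'>0$, uniformly for small $|\gamma|$. By \eqref{lift} the same inequality holds for $M_Y$, so $\sigma_Y>0$. The rest of (1) is contained in Theorem \ref{main} and Proposition \ref{unique}. Part (2) follows from Theorems \ref{exist}(3) and \ref{GH}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{example}]
Let $f$ be the projection to $Y=\mathbb P^m$, and let $\beta$ be the Fubini--Study metric with $\Ric(\beta)=(m+1)\beta$. By adjunction we can take $\theta=(m+1-k)\beta$.

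The hypersurfaces of degree $d+2$ in $\mathbb P^{d+1}$ having a singular point of Hessian rank at most two form a set of codimension at least $1+d(d-1)/2>m$. So no fibre of a general $X$ is of this kind. By the Morse lemma with parameters, near a critical point of $f$ the equation of $X$ takes the form
\[
x_1^2+x_2^2+x_3^2=g(y,x_4,\dots,x_{d+1}).
\]
On the quadric $\{x_1^2+x_2^2+x_3^2=c\}\subset\mathbb C^3$, the volume form defined by the residue is a constant times $|x|^{-2}$ times the area measure. The quadric has area at most $Cr^4$ in the ball of radius $r$ about the origin. So the mass of this volume form in the unit ball is bounded independently of $c$. By Fubini's theorem, $\nu\le C\beta^m$.

Put $D=E^\beta-mE$, so that $D\ge J/(m+1)-C$. The ordinary Mabuchi energy of $\mathbb P^m$ is minimized by $\beta$. This says that the entropy of $\MA(\psi)$ relative to $\beta^m/V_Y$ is at least $(m+1)D(\psi)$. Therefore
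\[
M_Y\ge(m+1)D-C-(m+1-k)D=kD-C .
\]
Hence $\sigma_Y>0$, and Theorem \ref{main} applies.
\end{proof}

\end{document}
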